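\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hh}{\mathbb{H}^2}
\newcommand{\TO}{\mathcal{L}}
\newcommand{\Teich}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Lower bounds for resonances of generic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the geometrically finite hyperbolic surfaces of infinite area of a fixed topological type, with or without cusps, and with Euler characteristic at most $-2$. We prove that for almost every such surface, every $\sigma<0$ and every $\beta<\log 2$, the number of resonances with $\Re s\geq\sigma$ and $|\Im s|\leq T$ exceeds $T^{1+\beta/\log\log T}$ for arbitrarily large $T$. The same holds on a dense $G_\delta$ subset of Teichm\"uller space. No arithmetic structure and no condition on the dimension of the limit set are needed. The proof uses complex strip deformations to transfer resonances from an embedded pair of pants to the ambient surface.
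\end{abstract}

\maketitle

\section{Introduction and results}

Let $X=\Gamma\backslash\Hh$ be a geometrically finite hyperbolic surface of infinite area, let $\Delta_X$ be its Laplacian, and let $\delta$ be the Hausdorff dimension of the limit set of $\Gamma$. The resolvent
\[
R_X(s)=\big(\Delta_X-s(1-s)\big)^{-1}\colon C_0^\infty(X)\to C^\infty(X)
\]
continues meromorphically from $\{\Re s>\frac12\}$ to $\C$, see \cite{GZ95}. Its poles are the \emph{resonances} of $X$. We write $\mathcal R_X$ for the multiset that they form.

Resonances can be read off from the lengths $\ell_\gamma$ of the oriented primitive closed geodesics $\gamma$. The Selberg zeta function is defined for $\Re s>1$ by
\begin{equation}\label{euler}
Z_X(s):=\prod_{\gamma}\prod_{k=0}^\infty\big(1-e^{-(s+k)\ell_\gamma}\big),
\qquad\text{so that}\qquad
\frac{Z_X'}{Z_X}(s)=\sum_\gamma\sum_{k=1}^\infty\frac{\ell_\gamma\, e^{-sk\ell_\gamma}}{1-e^{-k\ell_\gamma}}.
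\end{equation}
Borthwick--Judge--Perry \cite[Theorems 1.1 and 4.1]{BJP} showed that $Z_X$ is the product of an entire function of order two and a power of the Gamma function at $s-\frac12$, and that its non-real zeros are exactly the non-real resonances, with multiplicities. In particular,
\begin{equation}\label{growth}
|Z_X(s)|\leq \exp\big(C_X|s|^3\big)\qquad\text{for } \Im s>1 .
\end{equation}

We are interested in the counting functions
\begin{align*}
N_X(\sigma,T)&:=\#\{s\in\mathcal R_X : \Re s\geq\sigma,\ |\Im s|\leq T\},\\
M_X(\sigma,T)&:=\#\{s\in\mathcal R_X : \Re s\geq\sigma,\ |\Im s-T|\leq 1\}.
\end{align*}
For surfaces without cusps, the fractal Weyl upper bound $N_X(\sigma,T)=O(T^{1+\delta})$ is due to Zworski \cite{Zw}, and its local form $M_X(\sigma,T)=O(T^\delta)$ to Guillop\'e--Lin--Zworski \cite{GLZ}. Naud--Pohl--Soares \cite{NPS} obtained both bounds, up to logarithmic factors, for the torsion-free subgroups of finite index in the non-cofinite Hecke triangle groups, whose quotients have cusps. Improvements for $\sigma>\delta/2$ can be found in \cite{Naud,Dy,Cun,So}.

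The fractal Weyl conjecture \cite{GZ99,LSZ} predicts that the exponents above are attained when $\sigma$ is sufficiently negative. Here much less is known. Guillop\'e--Zworski \cite{GZ99} showed that for each $\epsilon>0$ there is a $\sigma$ for which $N_X(\sigma,T)$ is not $O(T^{1-\epsilon})$. This is less than the linear growth displayed by a hyperbolic cylinder. Jakobson--Naud \cite{JN} proved omega lower bounds for the local density of resonances. These are logarithmic when $\delta>\frac12$, and polynomial for subgroups of certain arithmetic groups with $\delta>\frac34$.

In this article we let the hyperbolic metric vary. Fix an oriented surface $\Sigma$ of genus $g$ with $n_F\geq1$ ends designated as funnels and $n_C\geq0$ ends designated as cusps. Let $\Teich$ be the Teichm\"uller space of complete hyperbolic metrics of this type, with the lengths of the funnels allowed to vary. Fenchel--Nielsen coordinates identify $\Teich$ with an open subset of $\R^d$, where $d=6g-6+3n_F+2n_C$, and so define a class of Lebesgue null sets. We write $X_\tau$ for the surface corresponding to $\tau\in\Teich$. We prove the following.

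\begin{thm}\label{main}
Suppose that $\chi(\Sigma)=2-2g-n_F-n_C\leq-2$. There is a dense $G_\delta$ set $\mathcal G\subset\Teich$ of full Lebesgue measure such that for all $\tau\in\mathcal G$, all $\sigma<0$ and all $0<\beta<\log2$ we have
\[
\limsup_{T\to+\infty}\ \frac{N_{X_\tau}(\sigma,T)}{T^{\,1+\beta/\log\log T}}=+\infty .
\]
\end{thm}

This has consequences for the local counting function and for the growth of the zeta function, which are the other two quantities bounded from above in \cite{GLZ,NPS}.

\begin{cor}\label{cor}
Let $\tau\in\mathcal G$ and $X=X_\tau$. For all $\sigma<0$ and all $0<\beta<\log 2$ we have
\[
\limsup_{T\to+\infty}\frac{M_X(\sigma,T)}{T^{\,\beta/\log\log T}}=+\infty,
\qquad
\limsup_{T\to+\infty}\ \sup_{x\geq\sigma}\frac{\log|Z_X(x+iT)|}{T^{\,\beta/\log\log T}}=+\infty .
\]
\end{cor}

The first statement follows from Theorem~\ref{main} by summing over unit windows. The second follows from the first, applied with $\sigma/2$, by Jensen's formula in the disk with center $x_0+iT$ and radius $x_0+|\sigma|$, where $x_0$ is large and fixed.

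To our knowledge, these are the first lower bounds for infinite-area hyperbolic surfaces in which the number of resonances per unit window outgrows every power of $\log T$ without an arithmetic hypothesis. They apply for arbitrarily small $\delta$, and they hold in every strip that reaches past the imaginary axis. They do not settle the fractal Weyl conjecture, since the exponent $\beta/\log\log T$ tends to zero.

The proof borrows from several sources. The use of plurisubharmonic functions to obtain generic lower bounds for resonances goes back to Christiansen \cite{Chr}. It was applied in \cite{BCHP} to the counting function in large disks for variable curvature perturbations of hyperbolic manifolds. Strip deformations were introduced by Thurston \cite{Th}, and their infinitesimal theory is due to Danciger--Gu\'eritaud--Kassel \cite{DGK}. Function spaces adapted to the scale $|\Im s|^{-1}$ come from \cite{GLZ}. The approximation of zeta functions of degenerating surfaces by finite determinants appears, at low frequency, in \cite{We,PV,LMPT}. The finite matrix that we meet at high frequency is a relative of the Walsh model for open baker's maps of Nonnenmacher--Zworski \cite{NZ}.

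\section{Proof of Theorem~\ref{main}}

We first describe the strategy. The details occupy Sections~\ref{sec:count}--\ref{sec:average}.

At height $t$, a closed geodesic enters \eqref{euler} with the phase $e^{-it\ell_\gamma}$. If $t$ and the metric are moved along a curve on which the numbers $t\ell_\gamma$ do not decrease, then giving the curve parameter a negative imaginary part turns these phases into damping factors. In Section~\ref{sec:count} we construct a quantity $U$ that counts the zeros of $Z_X$ near $it$, is subharmonic in the curve parameter, and depends only on the values of $Z_X'/Z_X$ on the line $\Re s=2$. By the Poisson inequality, zeros of the damped zeta function force zeros of the undamped ones, on average.

We apply this principle twice. In Section~\ref{sec:pants} we consider a pair of pants with two bounded boundary lengths and one long boundary, of length about $2m$. We damp all geodesics that wind more than once at a time around one of the two short ends. The remaining geodesics are coded by sequences of signs, and each sign contributes almost exactly $m$ to the length. At height $t\approx e^{(J+1)m}$ the transfer operator is then close to a well-conditioned matrix of size $2^{J+2}$, as long as $J$ is somewhat smaller than $e^m$. This produces about $2^Jm$ zeros in a unit window, where $J\approx\log t/\log\log t$.

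In Section~\ref{sec:strip} we find such pairs of pants, with $m$ arbitrarily large, inside $X_\tau$. A complex strip deformation damps every geodesic that leaves them. Both deformations tend to the identity as $m\to\infty$, so a Lebesgue density argument completes the proof in Section~\ref{sec:average}.

Throughout Sections~\ref{sec:count}--\ref{sec:strip} we fix
\[
0<\eta<\tfrac1{10},\qquad -\tfrac\eta2<\sigma<0,\qquad \kappa:=\tfrac{|\sigma|}{8},\qquad Q\geq2 .
\]
We set $H_Q:=\{\zeta\in\C:|\zeta|\leq Q,\ \Im\zeta\leq0\}$ and $d\omega(\xi):=d\xi/(\pi(1+\xi^2))$.

\subsection{A subharmonic count of zeros}\label{sec:count}

Let $I$ be the segment from $2-4i$ to $2+4i$, and let
\[
R:=\{z\in\C:\sigma<\Re z<2,\ |\Im z|<5\}.
\]
Let $L\geq1$ and $P\in\N$. For a continuous function $f$ on $I$ we set
\[
\mu(z):=e^{L(\kappa+z+z^2)},\qquad p_j(f):=\frac1{2\pi i}\int_I f(z)\mu(z)^j\,dz .
\]
We equip the algebra $\C[v]/(v^{P+1})$ with the norm $\|\sum_{k\leq P}c_kv^k\|:=\sum_{k\leq P}|c_k|$, which is submultiplicative, and define
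\[
U(f):=\log\Big\|\exp\Big(-\sum_{j=1}^P\frac{p_j(f)}{j}\,v^j\Big)\Big\| .
\]

\begin{lem}\label{lem:U}
\begin{enumerate}
\item If $\sup_I|f|\leq e^L$, then $0\leq U(f)\leq9PL$.
\item If $\sup_I|f-\tilde f|\leq e^{-9PL}$, then $|U(f)-U(\tilde f)|\leq1$.
\item Let $\zeta\mapsto f_\zeta\in C(I)$ be continuous on $H_Q$ and holomorphic in its interior, with $\sup_I|f_\zeta|\leq e^L$. Then
\[
U(f_{-i})\leq\int_{-Q}^QU(f_\xi)\,d\omega(\xi)+\frac{18PL}{Q}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $I$ we have $|\mu|\leq e^{(6+\kappa)L}$, so $|p_j(f)|\leq e^{7jL}\sup_I|f|$. In (1), the exponential has constant term $1$, and its coefficients are majorized by those of $(1-e^{8L}v)^{-1}$. In (2), we have $\sum_{j\le P}|p_j(f-\tilde f)|\leq1$, and we use submultiplicativity.

In (3), $U(f_\zeta)$ is the logarithm of a sum of moduli of holomorphic functions, so it is subharmonic. Consider the harmonic measure of $H_Q$ seen from $-i$. On the diameter it is at most $d\omega$, and the semicircle has mass $\frac4\pi\arctan\frac1Q\leq\frac2Q$. On the semicircle we apply (1).
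\end{proof}

The next lemma shows that $U$ counts zeros.

\begin{lem}\label{lem:zeros}
There exists $L_0=L_0(\sigma)$ such that the following holds for $L\geq L_0$. Let $F$ be holomorphic on $\{|z|\leq30\}$ and have no zeros with $\Re z>1$. Suppose that
\begin{equation}\label{mild}
\log|F(z)/F(2)|\leq e^{\kappa L/2}\qquad\text{for }|z|\leq30 .
\end{equation}
Let $\rho_1,\dots,\rho_k$ be the zeros of $F$ in $R$, with multiplicities. Then
\[
U(F'/F)\leq3kL+1 .
\]
If $k\leq P$, then also
\[
U(F'/F)\geq\sum_{l=1}^k\log^+|\mu(\rho_l)|-1 .
\]
\end{lem}

\begin{proof}
Implied constants depend only on $\sigma$. By Jensen's formula, $F$ has $O(e^{\kappa L/2})$ zeros $\rho$ with $|\rho-2|\leq12$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit},
\[
\frac{F'}{F}(z)=\sum_{|\rho-2|\leq12}\frac1{z-\rho}+f_0(z)\qquad\text{for }|z-2|\leq6,
\]
where $f_0$ is holomorphic and $O(e^{\kappa L/2})$. This disk contains $\overline R$.

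Let $R':=\{\sigma/2<\Re z<2,\ |\Im z|<4\}$. Since $\log|\mu(x+iy)|=L(\kappa+x+x^2-y^2)$, we have $|\mu|\leq e^{-\kappa L}$ on $\overline R\setminus(R'\cup I)$. Each zero $\rho$ is at distance at least $|\sigma|/4$ from one of the two paths $\partial R\setminus I$ and $\partial R'\setminus I$. Closing $I$ with that path gives
\[
\frac1{2\pi i}\int_I\frac{\mu(z)^j}{z-\rho}\,dz=\mathbf 1_R(\rho)\,\mu(\rho)^j+O(e^{-\kappa jL}).
\]
The function $f_0$ is treated with either path. Therefore
\[
p_j(F'/F)=\sum_{l=1}^k\mu(\rho_l)^j+O\big(e^{\kappa L/2-\kappa jL}\big).
\]
For large $L$ these errors sum to at most $1$. Hence $U(F'/F)$ differs by at most $1$ from $\log\|\prod_l(1-\mu(\rho_l)v)\|$. The upper bound follows from $|\mu(\rho_l)|\leq e^{(2+\kappa)L}$. If $k\leq P$, the product is not truncated, and its norm is at least its maximum on the unit circle. By Jensen's formula, this maximum is at least $\prod_l\max(1,|\mu(\rho_l)|)$.
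\end{proof}

For a hyperbolic surface $X$ and $t\in\R$ we write
\[
U(X,t):=U\big(z\mapsto (Z_X'/Z_X)(z+it)\big).
\]

\subsection{Pairs of pants and transfer operators}\label{sec:pants}

Fix $A\geq2$, and let $A_1,A_2\in\{1\}\cup[1+A^{-1},A]$. For large $m$ we set
\[
\lambda:=e^m,\qquad a_j:=\begin{pmatrix}A_j&A_j^2-1\\1&A_j\end{pmatrix},\qquad \iota(x):=-\frac{\lambda}{x}.
\]
The elements $a_1$ and $\iota a_2\iota^{-1}$ have traces $2A_1$ and $2A_2$. Their product has trace $-2\cosh(\ell_3/2)$, where
\begin{equation}\label{defm}
2\cosh(\ell_3/2)=\lambda-2A_1A_2+(A_1^2-1)(A_2^2-1)\lambda^{-1}.
\end{equation}
Hence they freely generate the group of the pair of pants $Y(m)$ with boundary lengths $2\operatorname{arccosh}A_1$, $2\operatorname{arccosh}A_2$ and $\ell_3$, see \cite{Gol}. Length zero stands for a cusp. As $m\to\infty$ we have $m=\ell_3/2+o(1)$ and $\partial m/\partial\ell_3\to\frac12$.

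Let $J$ be an even integer and $b$ a real number, and suppose that
\begin{equation}\label{param}
\lambda^{1/2}\leq J\leq\lambda^{1-2\eta},\qquad \tfrac32Jm\leq b\leq3Jm,\qquad 7\cdot2^Jm\leq P\leq10\cdot2^Jm,\qquad L=J^2 .
\end{equation}
We set
\begin{equation}\label{T0}
T_0:=\frac{\pi\lambda^{J+1}}{12A_1A_2},\qquad t_\zeta:=t+b\zeta,\qquad m_\zeta:=\frac{mt}{t_\zeta}.
\end{equation}

\begin{propo}\label{prop:pants}
Let $c_0:=\kappa^{3/2}/20$. If $m$ is sufficiently large in terms of $A,\eta,\sigma,Q$, if \eqref{param} holds, and if $T_0\leq t\leq2T_0$, then
\[
\int_{-Q}^QU\big(Y(m_\xi),t_\xi\big)\,d\omega(\xi)\geq\Big(c_0-\frac{18}{Q}\Big)PL .
\]
\end{propo}

In the rest of this section, implied constants depend only on $A,\eta,\sigma,Q$, and limits are taken as $m\to\infty$, uniformly in the other parameters. We put
\[
K:=2^{J+2},\qquad \varepsilon:=bm/\lambda .
\]
For large $m$ we have $J/\lambda\leq\varepsilon\leq\lambda^{-\eta}$.

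\subsubsection*{Coding}
A \emph{letter} is a pair $\alpha=(j,k)$ with \emph{type} $j\in\{1,2\}$ and $k\in\Z\setminus\{0\}$. It is \emph{short} if $k=\pm1$. A \emph{word} is a finite sequence of letters whose types alternate, and it is called short if all its letters are. Apart from the classes of $a_1^{\pm1}$ and $\iota a_2^{\pm1}\iota^{-1}$, the primitive conjugacy classes of the group correspond bijectively to the primitive cyclic words. The word $w=\alpha_1\cdots\alpha_n$ stands for $h_w:=h_{\alpha_1}\circ\dots\circ h_{\alpha_n}$, where $h_{(j,k)}:=a_j^k\iota$.

The diagonal entries of $a_j^k$ equal $\cosh k\vartheta$ and its lower left entry equals $\sinh k\vartheta/\sinh\vartheta$, where $\cosh\vartheta=A_j$. The latter is to be read as $k$ if $A_j=1$. Let $S_\alpha$ be the modulus of the lower left entry, and let $q_\alpha$ be the diagonal entry divided by the lower left entry. Then
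\begin{equation}\label{maps}
h_\alpha(x)=q_\alpha+\frac{x}{S_\alpha^2(\lambda-q_\alpha x)},\qquad
h_\alpha'(x)=\lambda^{-1}S_\alpha^{-2}\Big(1-\frac{q_\alpha x}{\lambda}\Big)^{-2}.
\end{equation}
We have $S_\alpha\geq|k|$ and $|q_\alpha|\leq A_j$. For the short letters, $S_\alpha=1$ and $q_\alpha=\pm A_j$.

We use \eqref{maps} also for complex $m$ with large real part. All $h_\alpha$ then map the disk $D:=\{|x|<2A\}$ into $\frac34D$. For a cyclic word $\gamma=\alpha_1\cdots\alpha_n$, the derivative of $h_\gamma$ at its fixed point in $D$ is $e^{-\ell_\gamma(m)}$, where
\begin{equation}\label{length}
\ell_\gamma(m)=nm+2\sum_{l=1}^n\log S_{\alpha_l}+E_\gamma(m).
\end{equation}
Here $E_\gamma$ is the sum of the terms $2\log(1-q_{\alpha_l}x/\lambda)$ along the periodic orbit. It is holomorphic in $m$, real for real $m$, and $O(n/|\lambda|)$. By Cauchy's estimate, $E_\gamma'=O(n/|\lambda|)$ as well.

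\subsubsection*{The deformation}
For $\zeta\in H_Q$ and $z$ in a small fixed neighborhood of $I$, let $F_\zeta(z)$ be the Euler product \eqref{euler} of the pair of pants, formed with $s=z+it_\zeta$ and the lengths $\ell_\gamma(m_\zeta)$. The first two boundary lengths do not depend on $m$. For real $\xi$ we have $F_\xi(z)=Z_{Y(m_\xi)}(z+it_\xi)$.

To check convergence, we multiply the three terms of \eqref{length} by $it_\zeta$. The first product is $in\,t_\zeta m_\zeta=in\,tm$, which is purely imaginary. The second has non-negative real part, because $\Re(it_\zeta)=-b\Im\zeta\geq0$. Since $m_\zeta-m=O(bm/t)$, the third satisfies
\[
\Re\big(it_\zeta E_\gamma(m_\zeta)\big)=O(nb/\lambda)+O\big(t\,|m_\zeta-m|\,n/\lambda\big)=O(n\varepsilon).
\]
Also $\ell_\gamma(m_\zeta)=\ell_\gamma(m)+o(n)$. Thus $\Re\big(s\,\ell_\gamma(m_\zeta)\big)\geq\frac32\ell_\gamma(m)$, and this is clear for the first two boundary geodesics too. By \eqref{length}, the sum of $e^{-\ell_\gamma(m)}$ over the cyclic words of length $n$ is at most $(C/\lambda)^n$. It follows that the series for $F_\zeta'/F_\zeta$ converges uniformly and is $O(1)$ on $I$. Lemma~\ref{lem:U}(3) now gives
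\begin{equation}\label{poisson1}
U(F_{-i}'/F_{-i})\leq\int_{-Q}^QU\big(Y(m_\xi),t_\xi\big)\,d\omega(\xi)+\frac{18PL}{Q}.
\end{equation}

The zeros of $F_{-i}$ can be located.

\begin{lem}\label{lem:model}
For large $m$, the function $F_{-i}$ extends holomorphically to $\{|z|\leq30\}$ and satisfies the hypotheses of Lemma~\ref{lem:zeros}. In the domain $V:=\{|z|<30,\ \Re z>-\eta/2\}$, the counting measure of its zeros, divided by $Km$, converges weakly to the measure $dy/2\pi$ on the imaginary axis.
\end{lem}

\begin{proof}
Let $|z|\leq31$, and write
\[
s:=z+b+it,\qquad m':=m_{-i},\qquad \lambda':=e^{m'},\qquad u:=e^{-sm'}=e^{-zm'}e^{-itm}.
\]
All maps $h_\alpha$ are now formed with $\lambda'$. We have $|u|=e^{-m\Re z+o(1)}$. Since $\Re s\to\infty$, the Euler factors of the first two boundary geodesics tend uniformly to $1$, and we ignore them.

\emph{Step 1: the transfer operator.} Let $H^2(D)$ be the Bergman space, and let $\mathcal H$ be the Hilbert sum of copies of $H^2(D)$ indexed by the words $w=w_1\cdots w_J$ of length $J$. We set $w^-:=w_1\cdots w_{J-1}$ and
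\[
S_w:=\prod_{l=1}^JS_{w_l},\qquad \varpi(w):=\prod_{l=1}^JS_{w_l}^{-2m(J+1-l)} .
\]
For $f=(f_w)\in\mathcal H$ we define
\[
(\TO_zf)_w(x):=\sum_{\alpha}\frac{\varpi(w)}{\varpi(\alpha w^-)}\,S_\alpha^{-2s}\Big(1-\frac{q_\alpha h_w(x)}{\lambda'}\Big)^{-2s}f_{\alpha w^-}\big(h_{w_J}(x)\big),
\]
where $\alpha$ runs over the letters for which $\alpha w$ is a word. Thus $\TO_z$ has one block for each word $\alpha w$ of length $J+1$. Since $\Re s\geq m(J+1)$, we have
\begin{equation}\label{weight1}
\Big|\frac{\varpi(w)}{\varpi(\alpha w^-)}\,S_\alpha^{-2s}\Big|=S_w^{-2m}S_\alpha^{2mJ-2\Re s}\leq(S_\alpha S_w)^{-2m}.
\end{equation}

Next we estimate $e(x):=-2\log(1-q_\alpha h_w(x)/\lambda')$. As a function of $m'$, the value $e(0)$ is holomorphic, real on the real axis, and $O(1/\lambda)$ for $|m'-m|\leq1$. As for $E_\gamma$ above, this gives $\Re(s\,e(0))=O(\varepsilon)$. By \eqref{maps} and the chain rule,
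\[
e'(x)=2q_\alpha\lambda^{-J-1}S_w^{-2}\big(1+O(J/\lambda)\big).
\]
Put $\varphi:=2t\lambda^{-J-1}$. Then $\psi:=\varphi A_1A_2$ lies in $[\frac\pi6,\frac\pi3]$, and for $x\in D$ we obtain
\begin{equation}\label{weight2}
\Big(1-\frac{q_\alpha h_w(x)}{\lambda'}\Big)^{-2s}=\chi_{\alpha w}\,e^{i\varphi q_\alpha x/S_w^2}\,\big(1+O(\varepsilon)\big),
\end{equation}
where $\chi_{\alpha w}$ has modulus one and does not depend on $x$.

Composition with a holomorphic map $D\to\frac34D$ has trace norm $O(1)$ on $H^2(D)$, as one sees by expanding in monomials. By \eqref{weight1} and \eqref{weight2}, the block $\alpha w$ has trace norm $O((S_\alpha S_w)^{-2m})$. These bounds are summable, so $\TO_z$ is a holomorphic family of trace class operators. The factors $\varpi$ cancel along closed chains of blocks. The standard fixed point formula for the trace of a weighted composition operator therefore gives
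\[
\tr(u\TO_z)^n=\sum_{\gamma}\frac{e^{-s\ell_\gamma(m')}}{1-e^{-\ell_\gamma(m')}},
\]
where $\gamma$ runs over all words of length $n$ if $n$ is even, and the sum is empty if $n$ is odd. Consequently $F_{-i}(z)=\det(1-u\TO_z)$ near $I$, and the determinant provides the extension.

\emph{Step 2: reduction to a matrix.} There are exactly $K$ short words of length $J+1$. We use them to index the coordinates of $\C^K$, and define $\mathsf A\colon\C^K\to\mathcal H$ and $\mathsf B\colon\mathcal H\to\C^K$ by
\[
(\mathsf Ac)_w(x):=\sum_{\alpha\ \mathrm{short}}c_{\alpha w}\,e^{i\varphi q_\alpha x},\qquad
(\mathsf Bf)_{\alpha w}:=\chi_{\alpha w}\,f_{\alpha w^-}(q_{w_J}),
\]
with $(\mathsf Ac)_w:=0$ if $w$ is not short. Both operators have norm $O(1)$. We claim that
\begin{equation}\label{approx}
\TO_z=\mathsf{AB}+\mathcal E,\qquad \|\mathcal E\|=O(\varepsilon),\qquad \|\mathcal E\|_{\mathrm{tr}}=O(\varepsilon K).
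\end{equation}

Indeed, let $\alpha w$ be short. Then the corresponding block of $\mathcal E$ has trace norm $O(\varepsilon)$, by \eqref{weight2} and because $h_{w_J}=q_{w_J}+O(1/\lambda)$ on $D$. There are $K$ such blocks, with at most two in each row and each column. For the other blocks we use $\sum_{|k|\geq2}|k|^{-2m}\leq1/\lambda$. Their norms sum to $O(1/\lambda)$ along each row and each column, and the sum of all their trace norms is
\[
O\big((2+1/\lambda)^{J+1}-2^{J+1}\big)=O(KJ/\lambda).
\]
Together with Schur's test, this proves \eqref{approx}.

The $K\times K$ matrix $\mathsf G:=\mathsf{BA}$ is given by
\[
(\mathsf Gc)_{w\alpha'}=\chi_{w\alpha'}\sum_{\alpha\ \mathrm{short}}e^{i\varphi q_\alpha q_{\alpha'}}\,c_{\alpha w}.
\]
Since $J$ is even, $\alpha$ and $\alpha'$ have different types, so $q_\alpha q_{\alpha'}=\pm A_1A_2$. Up to unitary factors on the left and on the right, $\mathsf G$ is therefore a direct sum of copies of
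\[
\begin{pmatrix}e^{i\psi}&e^{-i\psi}\\e^{-i\psi}&e^{i\psi}\end{pmatrix}.
\]
The singular values of this matrix are $2\cos\psi$ and $2\sin\psi$. Hence all singular values of $\mathsf G$ lie in $[1,\sqrt3]$, whatever the phases $\chi_{\alpha w}$ are.

\emph{Step 3: the determinant.} By \eqref{approx} we have $\|\TO_z\|=O(1)$ and $\|\TO_z\|_{\mathrm{tr}}=O(K)$. The singular values of $\TO_z$ beyond the $K$-th sum to $O(\varepsilon K)$. Weyl's inequality gives
\begin{equation}\label{upper}
\log|\det(1-u\TO_z)|\leq K\log(1+C|u|)+C|u|\varepsilon K .
\end{equation}
If $\Re z$ is positive and bounded away from $0$, then $u\to0$. In that case the determinant does not vanish, and $\log|\det(1-u\TO_z)|=O(K)$. In particular $\log|F_{-i}(z)/F_{-i}(2)|=O(K\lambda^{31})$ for $|z|\leq30$. Since $L=J^2$, this implies \eqref{mild}.

In $V$ we have $|u|\varepsilon\to0$ uniformly. Suppose that $z\in V$ and $|u|\geq2$. Then the singular values of $1-u\mathsf G$ lie between $|u|/2$ and $3|u|$, and
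\[
(1-u\mathsf{AB})^{-1}=1+u\mathsf A(1-u\mathsf G)^{-1}\mathsf B
\]
has norm $O(1)$. From \eqref{approx} and the factorization
\[
\det(1-u\TO_z)=\det(1-u\mathsf G)\,\det\big(1-u(1-u\mathsf{AB})^{-1}\mathcal E\big)
\]
we get $\log|\det(1-u\TO_z)|=K\log|u|+O(K)$.

We have shown that the subharmonic functions $(Km)^{-1}\log|F_{-i}|$ converge to $\max(-\Re z,0)$ locally uniformly in $V\setminus i\R$. By \eqref{upper} they are uniformly bounded above in $V$. A sequence of subharmonic functions with a uniform upper bound either tends locally uniformly to $-\infty$ or has a subsequence converging in $L^1_{\mathrm{loc}}$, see \cite[Theorem 4.1.9]{Hor}. The convergence therefore holds in $L^1_{\mathrm{loc}}(V)$. Taking Laplacians completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pants}]
We have $\overline R\subset V$. By Lemma~\ref{lem:model}, the number of zeros of $F_{-i}$ in $R$ is $(\frac5\pi+o(1))Km$, which is less than $7\cdot2^Jm\leq P$. So the lower bound of Lemma~\ref{lem:zeros} applies. It gives
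\[
U(F_{-i}'/F_{-i})\geq KmL\Big(\frac1{2\pi}\int_\R\max(\kappa-y^2,0)\,dy-o(1)\Big)=KmL\Big(\frac{2\kappa^{3/2}}{3\pi}-o(1)\Big).
\]
Since $Km\geq\frac25P$, the right-hand side exceeds $c_0PL$ for large $m$. We conclude by \eqref{poisson1}.
\end{proof}

\subsection{Complex strip deformations}\label{sec:strip}

From now on $\chi(\Sigma)\leq-2$, and we fix a point $\tau_*\in\Teich$. Constants may depend on $\tau_*,\eta,\sigma,Q$, but not on the integer $n$ introduced below.

\subsubsection*{A sequence of pairs of pants}
We choose disjoint simple closed curves $c_1,c_2$ on $\Sigma$ as follows. If $g\geq2$, they are two curves with connected complement. If $g=1$, then $c_1$ is non-separating and $c_2$ surrounds an end. If $g=0$, they surround two different ends. Since $\chi(\Sigma)\leq-2$, we can do this so that at least one funnel is not used.

Cutting $\Sigma$ along those $c_j$ that do not surround an end gives a connected surface $\Sigma'$ with at least four ends. Let $Y_0\subset\Sigma'$ be a pair of pants bounded by one copy of $c_1$, one copy of $c_2$ and a third curve $c_3$. The curve $c_3$ is essential and non-peripheral in $\Sigma'$. Hence some simple closed curve $c\subset\Sigma'$ has geometric intersection number $i(c,c_3)>0$. Let $Y_n$ be the image of $Y_0$ under the $n$-th power of the Dehn twist about $c$. The complement of $Y_n$ in the convex core is connected and contains the boundary of a funnel.

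We use Fenchel--Nielsen coordinates for a pants decomposition that includes $c_1$, $c_2$ and $c$ among its interior or boundary curves, and we let $\tau_1$ be the twist along $c$. In $X_\tau$, the geodesic realization $Y_n(\tau)$ of $Y_n$ is a pair of pants as in Section~\ref{sec:pants}, provided that $n$ is large. Its parameters $A_1,A_2$ are independent of $n$ and of $\tau_1$. We denote its third parameter, defined by \eqref{defm}, by $m_n(\tau)$.

The length of $c_3$ is a strictly convex proper function of $\tau_1$, with derivative at most $i(c,c_3)$ in modulus \cite{Ker}. Passing from $Y_0$ to $Y_n$ amounts to increasing $\tau_1$ by $n\ell_c$, if the direction of the Dehn twist is chosen accordingly. For large $n$ we thus have, uniformly for $\tau$ near $\tau_*$,
\begin{equation}\label{twist}
C^{-1}n\leq m_n(\tau)\leq Cn,\qquad C^{-1}\leq\frac{\partial m_n}{\partial\tau_1}\leq C .
\end{equation}

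\subsubsection*{Complex lengths}
The holonomy $\hol_\tau\colon\pi_1(\Sigma)\to\PSL_2(\R)$ depends analytically on $\tau$. It extends holomorphically, with values in $\PSL_2(\C)$, to a ball $\mathfrak B\subset\C^d$ about $\tau_*$. We use two classical facts, valid when $\mathfrak B$ is small.

First, $\tau$ is a holomorphic coordinate on the space of conjugacy classes of representations that are close to $\hol_{\tau_*}$ and send the cusp loops to parabolic elements. Second, all $\hol_\tau$ with $\tau\in\mathfrak B$ are quasiconformal deformations of $\hol_{\tau_*}$, by the stability theorem for geometrically finite groups \cite{Mar}. In particular, hyperbolic elements stay loxodromic.

Each length function $\ell_\gamma$ therefore extends to a holomorphic function on $\mathfrak B$ with positive real part. By the Schwarz lemma we may shrink $\mathfrak B$ so that
\begin{equation}\label{schwarz}
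|\ell_\gamma(\tau)-\ell_\gamma(\tau_*)|\leq\tfrac\eta2\,\ell_\gamma(\tau_*)\qquad\text{for all $\gamma$ and all }\tau\in\mathfrak B .
\end{equation}

\begin{lem}\label{lem:strip}
There are a ball $\mathfrak B'\subset\mathfrak B$ about $\tau_*$ and a constant $C$ with the following property. For each $n\geq1$, with $r_n:=e^{-Cn^2}$, there is a holomorphic map
\[
\mathfrak B'\times\{|x|<r_n\}\to\mathfrak B,\qquad(\tau,x)\mapsto\Phi_x(\tau),
\]
which is real at real points and satisfies $\Phi_0(\tau)=\tau$, such that for real $\tau$:
\begin{enumerate}
\item $\ell_\gamma(\Phi_x(\tau))=\ell_\gamma(\tau)$ for every closed geodesic $\gamma$ in $Y_n(\tau)$, including those in its boundary;
\item $W_\gamma:=\partial_x\,\ell_\gamma(\Phi_x(\tau))\big|_{x=0}\geq C^{-1}$ for every other closed geodesic $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
In the complement of $Y_0$ in the convex core, choose a maximal system of disjoint, pairwise non-isotopic, essential simple arcs with endpoints on funnel boundaries. It cuts this complement into disks, once-punctured disks, and annuli adjacent to $\partial Y_0$. Mark one endpoint of each arc. The $n$-th power of the Dehn twist turns this into a system of the same kind for $Y_n$.

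For real $\tau$, we realize these arcs as geodesics orthogonal to the boundary of the convex core, and extend them into the funnels. They are disjoint complete geodesics. A closed geodesic misses all of them exactly when it lies in $Y_n(\tau)$. Their lifts cut $\Hh$ into convex regions, whose adjacency graph is a tree.

\emph{Construction.} Let $\Lambda$ be a lift with a transverse orientation. Its marked endpoint lies on a boundary line of the convex hull of the limit set. Let $g(\Lambda)\in\pi_1(\Sigma)$ be the primitive element that translates along this line in the direction of the transverse orientation. Fix a region $o$. For $\gamma\in\pi_1(\Sigma)$, let $\Lambda_1,\dots,\Lambda_k$ be the lifts separating $o$ from $\gamma o$, ordered and transversely oriented from $o$ to $\gamma o$. With $g_l:=g(\Lambda_l)$ we set
\begin{equation}\label{cocycle}
\hol_\tau^x(\gamma):=\hol_\tau(g_1)^x\cdots\hol_\tau(g_k)^x\,\hol_\tau(\gamma).
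\end{equation}
Here $\hol_\tau(g_l)^x$ has the same axis as $\hol_\tau(g_l)$ and complex translation length $x\ell_{g_l}(\tau)$. The elements $g_l$ are determined topologically, so \eqref{cocycle} makes sense, and is holomorphic, for $(\tau,x)\in\mathfrak B\times\C$.

We have $g(\gamma\Lambda)=\gamma g(\Lambda)\gamma^{-1}$, and reversing the orientation of $\Lambda$ inverts $g(\Lambda)$. Since the regions form a tree, $\hol^x_\tau$ is a homomorphism, and a change of $o$ only conjugates it. On the stabilizer of any region it is therefore conjugate to $\hol_\tau$. This applies to the cusp loops and to $\pi_1(Y_n)$.

\emph{Size.} Fix a finite generating set of $\pi_1(\Sigma)$, and let $\phi$ be an automorphism induced by the Dehn twist. For a fixed element $\gamma$, the word length of $\phi^{\pm n}(\gamma)$ is $O(n)$. We choose the base regions compatibly with $\phi$. Then formula \eqref{cocycle} for $Y_n$ and $\phi^n(\gamma)$ is obtained from the one for $Y_0$ and $\gamma$ by applying $\phi^n$ to every element in it.

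For a matrix $h$ of determinant one and trace $2\cosh(\ell/2)$ we have
\[
h^x=\cosh(x\ell/2)+\frac{\sinh(x\ell/2)}{2\sinh(\ell/2)}\,(h-h^{-1}).
\]
The lengths $\ell$ occurring in \eqref{cocycle} are those of the funnels, so they do not depend on $n$. For each generator $\gamma$ and $|x|\leq1$, it follows that $\hol^x_\tau(\phi^n(\gamma))$ has norm at most $e^{Cn}$. Each generator is a word of length $O(n)$ in the images of the generators under $\phi^n$. Hence $\hol_\tau^x(\gamma)$ has norm at most $e^{Cn^2}$, and by the Schwarz lemma
\[
\hol^x_\tau(\gamma)=\hol_\tau(\gamma)+O\big(e^{Cn^2}|x|\big).
\]
If $\mathfrak B'$ is small and the constant in $r_n$ is large, then $\hol_\tau^x$ is conjugate to $\hol_{\Phi_x(\tau)}$ for a point $\Phi_x(\tau)\in\mathfrak B$. This defines $\Phi$ and proves (1).

\emph{First variation.} Let $\gamma$ be a closed geodesic that does not lie in $Y_n(\tau)$. We may take for $o$ a region that meets the axis of $\gamma$. Then $\Lambda_1,\dots,\Lambda_k$ are the lifts crossed by one period of the axis, and $k\geq1$.

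Normalize the axis of $\gamma$ to run from $0$ to $\infty$ in the upper half-plane. The axis of $g_l$ bounds the convex hull, so it equals the axis of $\gamma$ or is disjoint from it. Both axes cross $\Lambda_l$ in the same direction. In the disjoint case, the axis of $g_l$ therefore runs from $y_1$ to $y_2$ with $0<y_1/y_2<1$. The unit speed translation along it is generated by the vector field $(z-y_1)(y_2-z)/(y_2-y_1)$, whose linear coefficient is
\[
\nu_l=\frac{y_2+y_1}{y_2-y_1}\geq1 .
\]
If the axes coincide, this coefficient is $\nu_l=1$. Since $\hol_\tau(\gamma)$ is diagonal, only the linear coefficients contribute to the derivative of the trace of \eqref{cocycle}. We obtain $W_\gamma=\sum_{l=1}^k\nu_l\,\ell_{g_l}(\tau)$. This is at least the length of the shortest funnel boundary, which proves (2).
\end{proof}

We now choose the parameters as functions of $n$ alone. Let $m_*:=m_n(\tau_*)$, let $J$ be the largest even integer not exceeding $e^{(1-3\eta)m_*}$, and set
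\[
b:=2Jm_*,\qquad P:=\lceil8\cdot2^Jm_*\rceil,\qquad L:=J^2,\qquad\theta:=(PL)^2 .
\]
For large $n$ and real $\tau\in\mathfrak B$, \eqref{schwarz} gives $|m_n(\tau)-m_*|\leq\eta m_*$. Hence \eqref{param} holds with $m=m_n(\tau)$. We write $T_0(\tau)$ for the height \eqref{T0} attached to $Y_n(\tau)$.

\begin{propo}\label{prop:cut}
For all sufficiently large $n$, all real $\tau\in\mathfrak B'$ and all $t\geq T_0(\tau)/2$ we have
\[
U\big(Y_n(\tau),t\big)\leq\int_{-Q}^QU\big(X_{\Phi_{\theta\xi/t}(\tau)},t\big)\,d\omega(\xi)+\frac{18PL}{Q}+1 .
\]
\end{propo}

\begin{proof}
We have $\log\theta=O(J)$, and $\log(1/r_n)=O(m_*^2)=o(J)$ by \eqref{twist}. On the other hand, $\log t\geq Jm_*/2$. Therefore
\begin{equation}\label{small}
\frac{\theta^2}{t\,r_n^2}\to0\qquad\text{as }n\to\infty .
\end{equation}
Let $\zeta\in H_Q$ and $x:=\theta\zeta/t$. By \eqref{schwarz} and Cauchy's estimates in the disk of radius $r_n$,
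\[
\ell_\gamma(\Phi_x(\tau))=\ell_\gamma(\tau)+xW_\gamma+O\big(|x|^2r_n^{-2}\ell_\gamma(\tau_*)\big),\qquad W_\gamma=O\big(r_n^{-1}\ell_\gamma(\tau_*)\big),
\]
where $W_\gamma:=0$ for the geodesics in $Y_n(\tau)$. For $z\in I$, it follows from \eqref{small} that
\begin{align*}
\Re\big((z+it)\,\ell_\gamma(\Phi_x(\tau))\big)&=2\ell_\gamma(\tau)+\theta W_\gamma|\Im\zeta|+o\big(\ell_\gamma(\tau_*)\big)\\
&\geq\tfrac32\ell_\gamma(\tau_*)+\theta W_\gamma|\Im\zeta|,
\end{align*}
uniformly in $\gamma$.

Let $f_\zeta(z)$ be the series in \eqref{euler}, formed with $s=z+it$ and the lengths $\ell_\gamma(\Phi_x(\tau))$. Since all $W_\gamma$ are non-negative, it converges uniformly on $H_Q\times I$ and is $O(1)$. So Lemma~\ref{lem:U}(3) applies to $f_\zeta$.

The geodesics in $Y_n(\tau)$ contribute to $f_\zeta(z)$ exactly the logarithmic derivative of $Z_{Y_n(\tau)}$ at $z+it$. At $\zeta=-i$, all other geodesics together contribute $O(e^{-\theta/C})$, which is less than $e^{-9PL}$ for large $n$. Lemma~\ref{lem:U}(2) gives $U(Y_n(\tau),t)\leq U(f_{-i})+1$, and the claim follows.
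\end{proof}

\subsection{Averaging over Teichm\"uller space}\label{sec:average}

For $\sigma<0$, $0<\beta<\log2$ and $k\in\N$, let $E=E(\sigma,\beta,k)$ be the set of $\tau\in\Teich$ such that
\begin{gather}
|Z_{X_\tau}(s)|\leq\exp(k|s|^3)\qquad\text{for }\Im s>1,\label{E1}\\
\#\{s\in\mathcal R_{X_\tau}:\Re s>\sigma,\ 1<\Im s<T\}\leq k\,T^{1+\beta/\log\log T}\qquad\text{for }T\geq100 .\label{E2}
\end{gather}
This set is closed. Indeed, suppose that a sequence in $E$ converges to $\tau$. By \eqref{schwarz}, applied at $\tau$, the zeta functions converge to $Z_{X_\tau}$ for $\Re s>2$. By \eqref{E1} and Vitali's theorem, they converge locally uniformly for $\Im s>1$. So \eqref{E1} passes to the limit, and \eqref{E2} does so by Hurwitz's theorem.

Let $\mathcal G$ be the complement of the union of the sets $E(\sigma,\beta,k)$ with $\sigma$ and $\beta$ rational. By \eqref{growth}, every $\tau\in\mathcal G$ satisfies the conclusion of Theorem~\ref{main}. Closed null sets are nowhere dense. The theorem is therefore a consequence of the following statement.

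\begin{propo}
Each set $E(\sigma,\beta,k)$ has Lebesgue measure zero.
\end{propo}

\begin{proof}
Choose $\eta\in(0,\frac1{10})$ such that $\beta(1+2\eta)\leq(1-4\eta)\log2$. Increasing $\sigma$ enlarges $E$, so we may assume that $\sigma>-\eta/2$. Set $Q:=100/c_0$, with $c_0$ as in Proposition~\ref{prop:pants}.

Suppose that $E$ has positive measure, and let $\tau_*$ be a Lebesgue density point of $E$. We apply Section~\ref{sec:strip} at $\tau_*$. Let $r>0$ be small, and let $B_j\subset\R^d$ be the ball of radius $jr$ about $\tau_*$. For $j=1,2,3$ we set
\[
\Omega_j:=\{(\tau,t):\tau\in B_j,\ T_0(\tau)/j\leq t\leq2j\,T_0(\tau)\},
\]
and we equip these sets with the measure $d\tau\,dt/t$. We keep $r$ fixed and let $n\to\infty$.

\emph{Two changes of variables.} For $|\xi|\leq Q$, let $\Psi_\xi(\tau,t):=(\tau',t+b\xi)$, where $\tau'$ differs from $\tau$ only in the twist coordinate $\tau_1$ and is determined by
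\[
m_n(\tau')=m_n(\tau)\,\frac{t}{t+b\xi}.
\]
On $\Omega_1$ the required change of $m_n$ is $O(bm_*/t)=o(1/J)$. By \eqref{twist}, for large $n$ the map $\Psi_\xi$ is well defined and sends $\Omega_1$ injectively into $\Omega_2$. If we use $m_n$ as a coordinate in place of $\tau_1$, its Jacobian is $1+o(1)$. By \eqref{twist} again, its Jacobian with respect to $d\tau\,dt/t$ is bounded below by a positive constant independent of $n$ and $r$.

Next, let $\Theta_\xi(\tau,t):=(\Phi_{\theta\xi/t}(\tau),t)$. By \eqref{small} and Cauchy's estimates, $\Phi_{\theta\xi/t}$ tends to the identity in $C^1(B_2)$, uniformly in $\xi$ and $t$. It preserves $T_0$ by Lemma~\ref{lem:strip}(1). For large $n$, the map $\Theta_\xi$ therefore sends $\Omega_2$ injectively into $\Omega_3$, with Jacobian at least $\frac12$.

\emph{Lower bound.} Write $\mathcal U(\tau,t):=U(X_\tau,t)\geq0$. We apply Proposition~\ref{prop:pants} at $(\tau,t)\in\Omega_1$, and then Proposition~\ref{prop:cut} at each point $\Psi_\xi(\tau,t)$. For large $n$ this gives
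\[
\int_{-Q}^Q\int_{-Q}^Q\mathcal U\big(\Theta_{\xi'}\Psi_\xi(\tau,t)\big)\,d\omega(\xi')\,d\omega(\xi)\geq\Big(c_0-\frac{36}{Q}\Big)PL-1\geq\frac{c_0}{2}PL .
\]
Integrating over $\Omega_1$ and changing variables, we obtain
\begin{equation}\label{lower}
\int_{\Omega_3}\mathcal U(\tau,t)\,d\tau\,\frac{dt}{t}\geq c'\,PL\,\vol(B_3),
\end{equation}
where $c'>0$ is independent of $n$ and $r$.

\emph{Upper bound.} For every $\tau\in B_3$, Lemma~\ref{lem:U}(1) gives
\[
\int_{T_0/3}^{6T_0}\mathcal U(\tau,t)\,\frac{dt}{t}\leq9PL\log18\leq27PL .
\]
Now let $\tau\in E\cap B_3$. On $\Omega_3$ we have $\log t=O(Jm_*)=o(L)$, and $|Z_{X_\tau}(2+it)|$ is bounded below. By \eqref{E1}, Lemma~\ref{lem:zeros} applies to $F(z)=Z_{X_\tau}(z+it)$. Hence
\[
\mathcal U(\tau,t)\leq1+3L\,\#\{s\in\mathcal R_{X_\tau}:\Re s>\sigma,\ |\Im s-t|<5\}.
\]
Put $T:=7T_0(\tau)$. For large $n$ we have $\log T\leq(1+2\eta)Jm_*$ and $\log\log T\geq\log J\geq(1-4\eta)m_*$. Our choice of $\eta$ then gives $T^{\beta/\log\log T}\leq2^J$. Each resonance is counted for a set of $t$ of length at most $10$. By \eqref{E2},
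\[
\int_{T_0/3}^{6T_0}\mathcal U(\tau,t)\,\frac{dt}{t}\leq\log18+\frac{90L}{T_0}\,k\,T\,2^J=O(2^JL)=o(PL).
\]

We insert these two upper bounds into \eqref{lower}, divide by $PL$, and let $n\to\infty$. The result is
\[
27\vol(B_3\setminus E)\geq c'\vol(B_3)
\]
for every sufficiently small $r$. This is impossible at a density point of $E$.
\end{proof}

\subsection{Conclusions}
A generic hyperbolic surface of infinite area with $\chi\leq-2$ inherits, along a sequence of heights, the resonance density of the thin pairs of pants that it contains. Theorem~\ref{main} says nothing about an individual surface, such as a given cover of a Hecke triangle orbifold. It also leaves out the types with $\chi=-1$, where the curve $c$ of Section~\ref{sec:strip} does not exist.

The factor $\log\log T$ comes from the condition $J\leq\lambda^{1-2\eta}$. This condition makes all short words of length $J$ contract by almost the same factor, which is what \eqref{weight2} and \eqref{approx} rely on. A fixed power of $T$ would require, in this model, a count of eigenvalues with $\lambda$ fixed and $J\to\infty$. We have not been able to obtain such a count.

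\end{document}
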